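# Global quantization of Poisson algebraic groups and of the variety of Lagrangian subalgebras

Claude

*Autonomous unpublished manuscript*

*MSC 2020:* Primary 17B37, 20G42; Secondary 16T05, 53D17.
*Keywords:* quantum groups, Poisson algebraic groups, coisotropic subgroups.

**Abstract.** We prove that a connected complex affine Poisson group is the semiclassical limit of a finitely generated quantum matrix group, flat over an algebraic curve, if and only if its unipotent radical is coisotropic. The very general members of the family are Noetherian, Artin–Schelter regular Hopf domains of the same dimension as the group. Every affine Poisson group is locally isomorphic to one satisfying the condition, but there is one of dimension four with no finitely generated quantization at all. We also quantize, over a curve, the Evens–Lu variety of Lagrangian subalgebras of any finite dimensional Lie bialgebra.

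## 1. Introduction

Quantum groups come in two forms. Drinfeld's [5] are topological Hopf algebras over formal power series, whose parameter can take no numerical value except zero. Those of Jimbo, or of Faddeev, Reshetikhin and Takhtajan [12], are ordinary finitely generated Hopf algebras depending algebraically on a parameter. Following Ciccoli and Gavarini [3, §5.2], we call the former *local* and the latter *global*.

Etingof and Kazhdan solved the existence problem for local quantum groups [7], and deduced that every Poisson algebraic group carries a compatible formal star product [8]. For global quantum groups we know only of special families, such as the Belavin–Drinfeld structures on reductive groups [10, 12] and the twists of unipotent groups [6]. For quasitriangular groups one can also keep the coproduct of the function algebra undeformed [2, 8], though the parameter remains formal. The global quantum duality principle [14] and its extension to subgroups [4] produce new global quantizations, but need one to start from.

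In this paper we determine which Poisson algebraic groups $G$ are limits of quantum matrix groups in the sense of [12]. *This happens exactly when the unipotent radical of $G$ is coisotropic*, or equivalently when the characters of $G$ Poisson-commute (Theorem 4.1). The quantization then exists over an algebraic curve, and its very general fibres have the basic ring-theoretic properties of the standard quantum function algebras. The condition is automatic unless the centre of $G$ contains a two-dimensional torus, and it can always be arranged without changing the Lie bialgebra. Some condition is necessary even for finite generation (Theorem 5.4).

The method extends to homogeneous spaces. It gives global quantizations of affine quotients by Poisson subgroups (Theorem 5.2). It also answers, in global form, the problem stated in [3, §2.4] of quantizing the variety of Lagrangian subalgebras of Evens and Lu [11] (Theorem 5.3). Formal star products on smooth spaces of this kind are due to [8, 17], and the wonderful compactification was treated in [13].

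The main difficulty is that a formal deformation of an algebraic subgroup can have a larger Zariski closure. We exclude this by placing $G$ in a quasitriangular object where all its invariant tensors survive quantization. To pass from power series to algebraic parameters we use finitely presented Rees algebras, an idea taken from Kontsevich's semi-formal deformations [16]. We do not claim that the curve can be taken rational, and we do not quantize arbitrary coisotropic subgroups.

## 2. The classical setting

### 2.1. Poisson groups and their doubles

The ground field is $\mathbb C$. Let $G$ be a connected affine Poisson algebraic group of dimension $d$. Its Poisson structure is a regular 1-cocycle $\pi:G\to\wedge^2\mathfrak g$, whose derivative is the cobracket $\delta$. A closed connected subgroup with Lie algebra $\mathfrak k$ is *coisotropic* if $\mathfrak k$ is a coideal, that is, $\delta(\mathfrak k)\subseteq\mathfrak k\wedge\mathfrak g$. It is a *Poisson subgroup* if $\delta(\mathfrak k)\subseteq\wedge^2\mathfrak k$.

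Let $\mathfrak d=\mathfrak d(\mathfrak g)=\mathfrak g\oplus\mathfrak g^*$ be the double, with invariant form $\langle\,,\rangle$. For dual bases put $r=\sum x_i\otimes\xi^i$ and $t=r+r_{21}$, so that $\delta(x)=[x\otimes1+1\otimes x,r]$. The adjoint action of $\mathfrak g$ on $\mathfrak d$ integrates to a rational action of $G$.

If $\mathfrak a\subseteq\mathfrak g$ is an ideal and a coideal, its orthogonal $\mathfrak a^\perp\subseteq\mathfrak d$ is a subalgebra, and $\mathfrak a^\perp/\mathfrak a=\mathfrak d(\mathfrak g/\mathfrak a)$. Hence $X/\mathfrak aX$ is a $\mathfrak d(\mathfrak g/\mathfrak a)$-module for every $\mathfrak d$-module $X$.

*Notation:* $N$ is the unipotent radical of $G$, $L=G/N$, and $Z$ is the maximal central torus of $G$. Their Lie algebras are $\mathfrak n$, $\mathfrak l$, $\mathfrak z$. We write $p:\mathfrak g\to\mathfrak l$ for the projection and fix a Levi section $\sigma:L\to G$.

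### 2.2. The unipotent radical

The radical can fail to be coisotropic only along $Z$.

**Lemma 2.1.** *One has $(p\otimes p)\,\delta(\mathfrak n)\subseteq\wedge^2p(\mathfrak z)$.*

*Proof.* Write the Killing form of $\mathfrak d$ as $\kappa(a,b)=\langle\Theta a,b\rangle$. By invariance, $\Theta[a,b]=[\Theta a,b]=[a,\Theta b]$.

On $\mathfrak g$ the form $\kappa$ is twice the Killing form of $\mathfrak g$, and its kernel there is $\mathfrak n+\mathfrak z$. Indeed, $\mathfrak n$ lies in the kernel, and the trace form of a rational representation of a reductive group has the same kernel as the differential of that representation.

It follows that $\Theta\mathfrak n\subseteq\mathfrak g^\perp=\mathfrak g$. This subspace is an ideal of $\mathfrak g$. It consists of ad-nilpotent elements, because $\operatorname{ad}(\Theta x)=\Theta\circ\operatorname{ad}x$. So it lies in the solvable radical, and $[\Theta\mathfrak n,\mathfrak g]\subseteq\mathfrak n$.

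Now let $x\in\mathfrak n$, and let $\xi\in\mathfrak g^*$ vanish on $\mathfrak n$. Then $[\xi,x]=\pm(\xi\otimes1)\delta(x)$ lies in $\mathfrak g$, and for all $y\in\mathfrak g$
$$\kappa([\xi,x],y)=\kappa(\xi,[x,y])=\langle\xi,[\Theta x,y]\rangle=0 .$$
Thus $(\xi\otimes1)\delta(x)\in\mathfrak n+\mathfrak z$. The claim follows by skew-symmetry. $\square$

**Proposition 2.2.** *(a) If $\dim Z\le1$, or if all characters $G\to\mathbb C^\times$ Poisson-commute, then $N$ is coisotropic.*

*(b) Some connected affine Poisson group with Lie bialgebra $\mathfrak g$ has coisotropic unipotent radical.*

*Proof.* (a) The first case is immediate from the lemma. For characters $\lambda,\mu$, the differential of $\{\lambda,\mu\}$ at the identity is $(d\lambda\otimes d\mu)\circ\delta$. The forms $d\lambda$ factor through $p$ and separate the points of $p(\mathfrak z)$, so the lemma gives the second case too.

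(b) Choose characters of $G$ which restrict to an isogeny $Z\to(\mathbb C^\times)^m$. Let $G_1$ be the identity component of their common kernel. Then $Z\times G_1\to G$ is an isogeny, and $G_1$ has no nontrivial central torus.

The restriction $\pi|_Z$ is a homomorphism from a torus to a vector group, so it vanishes. Therefore $(z,g)\mapsto\pi(g)$ is a cocycle with derivative $\delta$ on the algebraic group $\mathfrak z\times G_1$, where $\mathfrak z$ is a vector group. Apply (a) to this Poisson group. $\square$

### 2.3. Sklyanin brackets

A square matrix $T$ over a Hopf algebra is *multiplicative* if $\Delta T_{ij}=\sum_kT_{ik}\otimes T_{kj}$ and $\epsilon(T_{ij})=\delta_{ij}$. We write $T_1=T\otimes1$ and $T_2=1\otimes T$.

**Lemma 2.3.** *Suppose that $\mathbb C[G]$ is generated by the entries of a multiplicative matrix $T$, and that $\{T_1,T_2\}=[T_1T_2,\mathsf r]$ for a constant matrix $\mathsf r$. Then the characters of $G$ Poisson-commute.*

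*Proof.* Cyclicity of the trace gives
$$\{\operatorname{tr}T^a,\operatorname{tr}T^b\}=ab\operatorname{tr}\big(T_1^{a-1}T_2^{b-1}[T_1T_2,\mathsf r]\big)=0 .$$
A character is a composition factor of some tensor power of $T$, hence a root of its characteristic polynomial. It is therefore algebraic over the subalgebra generated by the $\operatorname{tr}T^a$. A derivation of $\mathbb C[G]$ which kills a subalgebra kills every element algebraic over it. Apply this in each argument of the bracket. $\square$

### 2.4. An enlarged double

In this subsection $N$ is coisotropic, so $p$ is a morphism of Lie bialgebras.

**Lemma 2.4.** *There is a Lie algebra retraction $\varpi:\mathfrak d(\mathfrak l)\to\mathfrak l$.*

*Proof.* The cocycle $(p\otimes p)\pi$ vanishes on $N$ and descends to the reductive group $L$. It is thus a coboundary, so the cobracket of $\mathfrak l$ comes from some $r_0\in\wedge^2\mathfrak l$.

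The Schouten square of $r_0$ is invariant and maps to zero in $\wedge^3(\mathfrak l/[\mathfrak l,\mathfrak l])$. So it is a combination of the elements $[\Omega^j_{12},\Omega^j_{23}]$, where the $\Omega^j$ are the Casimir tensors of the simple factors. For suitable $c_j\in\mathbb C$, the tensor $r_{\mathfrak l}=r_0+\sum c_j\Omega^j$ then solves the classical Yang–Baxter equation. As for any quasitriangular Lie bialgebra, $y+\eta\mapsto y+(\eta\otimes1)r_{\mathfrak l}$ is a retraction. $\square$

Put $\mathfrak e=\mathfrak d\oplus\mathfrak l$. We let $\mathfrak g$ act on $\mathfrak e$-modules through $x\mapsto(x,p(x))$. Modules over $\mathfrak d$ or over $\mathfrak l$ are regarded as $\mathfrak e$-modules through the two projections.

**Lemma 2.5.** *There is a finite dimensional self-dual $\mathfrak e$-module $V$ on which the action of $\mathfrak g$ integrates to a rational representation of $G$ whose matrix entries generate $\mathbb C[G]$. It can be chosen to have as direct summands the trivial module, $\mathfrak d$, and a faithful self-dual $L$-module $W$.*

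*Proof.* By Hochschild [15], $\mathfrak d$ has a faithful finite dimensional representation $\rho$ in which all ad-nilpotent elements, in particular those of $\mathfrak n$, act nilpotently. Let $Y=U(\mathfrak d)/\ker\rho$. Since $G$ is connected, its adjoint action on $U(\mathfrak d)$ descends to $Y$.

Let $(a,y)\in\mathfrak e$ act on $Y$ by $b\mapsto ab-b\,\sigma(y)$. Then $\sigma(\mathfrak l)\subseteq\mathfrak g$ acts by the adjoint action, and $\mathfrak n$ acts by left multiplication. This integrates to the rational action
$$\big(\exp(x)\,\sigma(l)\big)\cdot b=e^{x}\operatorname{Ad}_{\sigma(l)}b\qquad(x\in\mathfrak n,\ l\in L),$$
which is faithful on $N$. Take $V=\mathbb C\oplus\mathfrak d\oplus W\oplus Y\oplus Y^*$. Then $G$ embeds as a closed subgroup of $SL(V)$, so the entries generate $\mathbb C[G]$. $\square$

## 3. The quantum setting

### 3.1. Global quantizations

By a *curve* we mean a smooth connected affine curve $C$ with a regular function $\hbar$ which has a single, simple zero $o$. A property holds at a *very general* point if it holds outside a countable set. We put $\mathbb K=\mathbb C((\hbar))$.

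**Definition 3.1.** Let $\mathcal O$ be $\mathbb C[[\hbar]]$ or the coordinate ring of a curve.

(a) A *global quantization* of $G$ is a flat Hopf $\mathcal O$-algebra $F$, with uncompleted tensor products, such that $F/\hbar F\cong\mathbb C[G]$ as Poisson Hopf algebras. The bracket on $F/\hbar F$ is induced by $\hbar^{-1}(ab-ba)$.

(b) It is a *matrix quantization* if it is generated by the entries of a multiplicative matrix $T$ with
$$R\,T_1T_2=T_2T_1R ,$$
where $R\equiv1\bmod\hbar$ is a solution over $\mathcal O$ of the quantum Yang–Baxter equation.

### 3.2. The Etingof–Kazhdan functor

In this subsection $\mathfrak g$ is any finite dimensional Lie bialgebra. We use Ševera's form [21] of the construction of [7, 9].

Fix a Drinfeld associator $\Phi$. The *Drinfeld category* consists of the $\mathfrak d$-modules, with associativity constraint $\Phi(\hbar t_{12},\hbar t_{23})$ and braiding given by $e^{\hbar t/2}$. The module $\mathsf U=U(\mathfrak d)/U(\mathfrak d)\mathfrak g^*=U(\mathfrak g)$, with its usual coproduct, is a coalgebra in this category. We write $\Delta_0$ and $S_0$ for undeformed coproducts and antipodes.

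For a module $X$, identify the coinvariants $(\mathsf U\otimes X)_{\mathfrak g}$ with $X$ by $a\otimes v\mapsto S_0(a)v$. The inverse is $v\mapsto1\otimes v$. Applying $\Delta_0$ to the middle factor and rebracketing gives a map
$$\tau:(\mathsf U\otimes\mathsf U\otimes X)_{\mathfrak g}[[\hbar]]\longrightarrow\big((\mathsf U\otimes\mathsf U)_{\mathfrak g}\otimes(\mathsf U\otimes X)_{\mathfrak g}\big)[[\hbar]] .$$
Both sides are $(\mathsf U\otimes X)[[\hbar]]$. Modulo $\hbar$, the map $\tau$ has inverse $a\otimes v\mapsto a_{(1)}\otimes a_{(2)}v$.

**Theorem 3.2** ([7, 9, 21]). *The maps $(\epsilon\otimes1)\tau^{-1}$ define a product on $U_\hbar(\mathfrak g)=\mathsf U[[\hbar]]$ and an action of it on each $X[[\hbar]]$. Moreover:*

*(a) $U_\hbar(\mathfrak g)$ is a topological Hopf algebra quantizing $\mathfrak g$, with undeformed unit and counit. A morphism $f$ of Lie bialgebras induces the Hopf morphism $f_\hbar=U(f)[[\hbar]]$.*

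*(b) The action comes from a morphism $\alpha:U_\hbar(\mathfrak g)\to\mathcal D=U(\mathfrak d)[[\hbar]]$ lifting the inclusion. An element $J\equiv1\bmod\hbar$ of $\mathcal D\widehat\otimes\mathcal D$ makes $X\mapsto X[[\hbar]]$ a tensor functor from the Drinfeld category to $U_\hbar(\mathfrak g)$-modules.*

*(c) With coproduct $J^{-1}\Delta_0(\cdot)J$, the algebra $\mathcal D$ is a quasitriangular Hopf algebra and $\alpha$ is a Hopf morphism. Its $R$-matrix $\mathcal R=J_{21}^{-1}e^{\hbar t/2}J=1+\hbar r+\cdots$ lies in $\alpha(U_\hbar(\mathfrak g))\widehat\otimes\mathcal D$.*

We need two properties which can be read off from the formula for the action.

**Lemma 3.3.** *Let $\mathfrak a\subseteq\mathfrak g$ be an ideal and a coideal, let $f:\mathfrak g\to\mathfrak g/\mathfrak a$ be the projection, and let $X$ be any $\mathfrak d$-module.*

*(a) The projection $X[[\hbar]]\to(X/\mathfrak aX)[[\hbar]]$ intertwines the action of $u$ with that of $f_\hbar(u)$. In particular, taking $\mathfrak a=\mathfrak g$, every $\mathfrak g$-invariant functional on $X$ is $U_\hbar(\mathfrak g)$-invariant.*

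*(b) Each $(\mathfrak a^kX)[[\hbar]]$ is a submodule, and $\ker f_\hbar$ maps it into $(\mathfrak a^{k+1}X)[[\hbar]]$.*

*Proof.* Each Taylor coefficient of the action is a linear combination of composites of three kinds of maps: the Hopf operations of $U(\mathfrak g)$, the classical actions of $U(\mathfrak g)$, and the operators $t_{ij}$.

(a) All these maps are compatible with the projections $X\to X/\mathfrak aX$ and $\mathsf U\to U(\mathfrak g/\mathfrak a)$. For $t$, choose the basis $x_i$ to contain a basis of $\mathfrak a$. The terms of $r$ with $x_i\in\mathfrak a$ then project to zero, and the others give the canonical element of $\mathfrak d(\mathfrak g/\mathfrak a)$.

(b) Filter every module by $X_k=\mathfrak a^kX$, and tensor products by total degree. Since $\ker f_\hbar=\mathsf U_1[[\hbar]]$, it suffices to show that all the above maps are filtered. Only $t$ needs an argument.

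Put $\mathfrak g_0=\mathfrak g$, $\mathfrak g_1=\mathfrak a$, and $\mathfrak g_{i+1}=[\mathfrak a,\mathfrak g_i]$ for $i\ge1$. Then $\mathfrak g_iX_k\subseteq X_{i+k}$. The map $\nu(v)=\sum x_i\otimes\xi^iv$ satisfies
$$\nu(xv)=(\operatorname{ad}x\otimes1+1\otimes x)\,\nu(v)-\delta(x)(1\otimes v)\qquad(x\in\mathfrak g).$$
As $\delta(\mathfrak a)\subseteq\mathfrak a\wedge\mathfrak g$, induction gives $\nu(X_k)\subseteq\sum_{i+j=k}\mathfrak g_i\otimes X_j$. Hence $r$ is filtered, and so is $t$. $\square$

### 3.3. From power series to curves

Call a graded algebra $\mathcal A=\bigoplus_{n\ge0}\mathcal A_n$ *admissible* if $\mathcal A_0=\mathbb C[[\hbar]]$, it is generated by $\mathcal A_1$, each $\mathcal A_n$ is free of finite rank, and $\mathcal A/\hbar\mathcal A$ is commutative.

An admissible algebra is finitely presented. Indeed, $\mathcal A/\hbar\mathcal A$ is finitely presented, its relations lift by flatness, and the lifts suffice by Nakayama's lemma in each degree. We shall also use the quotients $\mathcal A/(x-1)=\varinjlim\mathcal A_n$, where $x\in\mathcal A_1$ is central.

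Suppose we are given finitely many algebras of these two kinds, together with finitely many elements, morphisms or antimorphisms between their tensor products, and identities among these. Only finitely many power series are needed to write down the data and to derive the identities from the relations.

Choose a countable algebraically closed field $k\subset\mathbb C$ containing the coefficients of these series. Let $\Lambda\subseteq k[[\hbar]]$ be the $k[\hbar]$-algebra they generate, and put $\mathfrak m=\Lambda\cap\hbar k[[\hbar]]$. All the data are then defined over $\Lambda$. We denote extension of scalars from $\Lambda$ by a subscript.

**Lemma 3.4.** *(a) Each graded piece of $\mathcal A_{\Lambda_{\mathfrak m}}$ is free.*

*(b) For every field $\mathbb E\supseteq\Lambda$, the algebra $\mathcal A_{\mathbb E}$ is Noetherian.*

*(c) There are a curve $C$ and an injective $k[\hbar]$-morphism $\Lambda\to\mathbb C[C]$ which agrees modulo $\hbar^2$ with the inclusion $\Lambda\subseteq\mathbb C[[\hbar]]$.*

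*Proof.* (a) The piece is a finite module over a local domain, and it becomes free over $\mathbb C[[\hbar]]$. Its closed and generic fibres thus have the same dimension.

(b) Choose a valuation ring $\mathcal V$ of $\mathbb E$ dominating $\Lambda_{\mathfrak m}$, with residue field $k'$. Intersect a graded one-sided ideal of $\mathcal A_{\mathbb E}$ with $\mathcal A_{\mathcal V}$, and reduce to $\mathcal A_{k'}$. This operation preserves inclusions. It also preserves dimensions in each degree, because finite torsion-free $\mathcal V$-modules are free.

The algebra $\mathcal A_{k'}$ is commutative and finitely generated. So graded one-sided ideals of $\mathcal A_{\mathbb E}$ satisfy the ascending chain condition, which suffices.

(c) By Néron desingularization (see [1, §4]), the inclusion $\Lambda\to k[[\hbar]]$ factors through a smooth $k[\hbar]$-algebra $\Lambda'$. After localizing, we may assume that $\Lambda'$ is a domain, étale over $k[\hbar,y_1,\dots,y_m]$. After subtracting polynomials in $\hbar$, we may assume that each $y_i$ maps into $\hbar^2k[[\hbar]]$.

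Choose $c_1,\dots,c_m\in\mathbb C$ algebraically independent over $k$. The equations $y_i=c_i\hbar^2$ cut out in $\operatorname{Spec}(\Lambda'\otimes_k\mathbb C)$ a curve étale over the $\hbar$-line. It contains the point $o$ given by $\Lambda'\to k[[\hbar]]\to k$. Take the component of $o$ and remove the other zeros of $\hbar$.

The resulting map $\Lambda'\to\mathbb C[C]$ is injective on $k[\hbar,y_1,\dots,y_m]$, hence injective. Agreement modulo $\hbar^2$ follows from étaleness. $\square$

By *descending to $C$* we mean extending scalars along this map and dividing by $\mathbb C[C]$-torsion. The resulting algebras are flat, and all structure maps pass to them. By (a) there is no torsion at $o$, so nothing changes modulo $\hbar^2$. Since $\Lambda$ is countable, evaluation at a very general point of $C$ is injective on $\Lambda$. The fibre at such a point is the extension of scalars along an embedding $\Lambda\hookrightarrow\mathbb C$.

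## 4. Matrix quantizations of Poisson algebraic groups

### 4.1. The main result

**Theorem 4.1** ("Existence of global quantum groups"). *For a connected complex affine Poisson group $G$ of dimension $d$, the following are equivalent.*

*(a) The unipotent radical of $G$ is coisotropic.*

*(b) The characters of $G$ Poisson-commute.*

*(c) $\mathbb C[G]$ is generated by the entries of a multiplicative matrix $T$ with $\{T_1,T_2\}=[T_1T_2,\mathsf r]$, where $\mathsf r$ solves the classical Yang–Baxter equation.*

*(d) $G$ has a matrix quantization over a curve.*

*When they hold, the quantization can be chosen so that its very general fibre $H$ is a Noetherian domain of Gelfand–Kirillov dimension $d$ and is Artin–Schelter regular of dimension $d$.*

The last property means that $H$ has global dimension $d$ and that, on either side, $\operatorname{Ext}^i_H(\mathbb C,H)$ is zero for $i\ne d$ and one-dimensional for $i=d$.

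*Proof.* Expanding $R=1+\hbar\mathsf r+\cdots$ gives (d)⇒(c). Lemma 2.3 gives (c)⇒(b), and Proposition 2.2 gives (b)⇒(a). We now assume (a) and put $\mathcal U=U_\hbar(\mathfrak g)$. We work over $\mathbb C[[\hbar]]$ until the last step.

**First step: a quasitriangular envelope.** Apply Theorem 3.2 to $\mathfrak l$, obtaining $\alpha_{\mathfrak l}$ and $J_{\mathfrak l}$. The retraction $\varpi$ makes $\mathcal B=U(\mathfrak l)[[\hbar]]$ a quasitriangular Hopf quotient of $U(\mathfrak d(\mathfrak l))[[\hbar]]$. Define
$$\beta=\varpi\,\alpha_{\mathfrak l}\,p_\hbar:\mathcal U\to\mathcal B,\qquad
\gamma=(\alpha\otimes\beta)\Delta:\mathcal U\to\mathcal E=\mathcal D\widehat\otimes\mathcal B=U(\mathfrak e)[[\hbar]] .$$

We make $\gamma$ a Hopf morphism by the twisting device of [20]. Since $\alpha$ is injective modulo $\hbar$, we can write $\mathcal R=(\alpha\otimes1)\mathcal R'$ uniquely. Put $Q=(\beta\otimes1)\mathcal R'$. Quasitriangularity gives
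$$Q\,(\beta u_{(1)}\otimes\alpha u_{(2)})=(\beta u_{(2)}\otimes\alpha u_{(1)})\,Q,$$
$$(\Delta\otimes1)Q=Q_{13}Q_{23},\qquad(1\otimes\Delta)Q=Q_{13}Q_{12}.$$

Place $Q$ in the two middle factors of $\mathcal E\widehat\otimes\mathcal E$. By the second line it is a Drinfeld twist. By the first line, $\gamma$ is a Hopf morphism for the twisted coproduct $Q^{-1}\Delta_{\mathcal E}(\cdot)Q$. This coproduct is quasitriangular, with $R$-matrix $\equiv1\bmod\hbar$. It is also conjugate to $\Delta_0$ by an element $\equiv1\bmod\hbar$.

For an $\mathfrak e$-module $M$, let $M_\hbar$ be $M[[\hbar]]$ with $\mathcal U$ acting through $\gamma$. We have obtained isomorphisms
$$M_\hbar\widehat\otimes M'_\hbar\cong(M\otimes M')_\hbar ,\tag{4.1}$$
equal to the identity modulo $\hbar$. If $\dim M<\infty$, the evaluation pairing then gives $(M^*)_\hbar\cong(M_\hbar)^*$.

**Second step: invariants survive.** We prove the following.

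> (∗) *For any $\mathfrak e$-module $M$, every $\mathfrak g$-invariant functional $\phi$ on $M$ lifts to a $\mathcal U$-invariant functional on $M_\hbar$.*

The functional $\phi$ factors through $\bar M=M/\mathfrak nM$, which is a module over $\mathfrak d(\mathfrak l)\oplus\mathfrak l$. By Lemma 3.3(a), the projection to $\bar M[[\hbar]]$ intertwines $\gamma(u)$ with
$$(\alpha_{\mathfrak l}\otimes\varpi\alpha_{\mathfrak l})\,\Delta(p_\hbar u)
=j^{-1}\cdot(1\otimes\varpi)\Delta_0(\alpha_{\mathfrak l}p_\hbar u)\cdot j,
\qquad j=(1\otimes\varpi)J_{\mathfrak l}.$$

Make $\bar M$ a $\mathfrak d(\mathfrak l)$-module through $a\mapsto(a,\varpi a)$. The middle factor on the right is then the action of $p_\hbar u$ given by Theorem 3.2. For this module structure $\phi$ is $\mathfrak l$-invariant, so it is $U_\hbar(\mathfrak l)$-invariant by Lemma 3.3(a). Hence $\phi\circ j$, composed with the projection, is the required lift.

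**Third step: the algebra and its specialization.** Take $V$ from Lemma 2.5, and let $T$ be the matrix of coefficients of $V_\hbar$. Let $F\subseteq\mathcal U^*$ be the subalgebra generated by the entries of $T$, without any completion. Let $F_n$ be the span of the coefficients of $V_\hbar^{\otimes n}$. These modules are free of finite rank, and they increase with $n$ because $1\in F_1$.

Since $T$ is multiplicative and $V_\hbar$ is self-dual, $F$ is a Hopf algebra. It is torsion-free, hence flat. The $R$-matrix of $\mathcal E$, acting on $V\otimes V$, gives a relation $RT_1T_2=T_2T_1R$. In particular
$$[F_1,F_1]\subseteq\hbar F_2 .\tag{4.2}$$

Thus $F/\hbar F=\mathbb C[G_0]$ for a closed subgroup $G_0\subseteq GL(V)$; recall that group schemes over $\mathbb C$ are reduced. The Poisson Hopf morphism $F/\hbar F\to U(\mathfrak g)^*$ has image $\mathbb C[G]$, so $G\subseteq G_0$. We must prove equality.

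By Chevalley's theorem, $G$ is the stabilizer in $GL(V)$ of a hyperplane $\ker\phi$ in some representation $M$. After twisting by a power of the determinant and adding a complement, we may take $M=\bigoplus_iV^{\otimes k_i}$.

The functional $\phi$ transforms under $G$ by a character $\chi$. This character factors through $L$, so it defines an $\mathfrak e$-module. Apply (∗) to $M\otimes\chi^{-1}$ and use (4.1). We obtain a morphism from $\bigoplus_iV_\hbar^{\otimes k_i}$ onto a $\mathcal U$-module of rank one, lifting $\phi$.

Its kernel is a submodule reducing to $\ker\phi$. The stability of this kernel is expressed by polynomial relations among the $T_{ij}$, valid in $F$. Modulo $\hbar$, these relations say that $G_0$ stabilizes $\ker\phi$. Therefore $G_0=G$, and $F$ is a matrix quantization of $G$.

**Fourth step: growth.** We show that $\operatorname{rank}F_n$ grows like $n^d$. The lower bound follows by reduction to $\mathbb C[G]$.

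For the upper bound, put $F_n'=F_n[\hbar^{-1}]\cap\mathcal U^*$. This is the dual of the image of $\mathcal U$ in $\operatorname{End}(V_\hbar^{\otimes n})$, so it is free of the same rank as $F_n$. It lies in $F$, since $F/\hbar F$ injects into $U(\mathfrak g)^*$. Hence $\bar F_n=F_n'/\hbar F_n'$ is a subspace of $\mathbb C[G]$. We bound it using the decomposition $\mathbb C[G]=\mathbb C[N]\otimes\mathbb C[L]$ given by $G=N\sigma(L)$.

Let $\mathcal I=\ker p_\hbar$. It is a coideal killed by $\beta$, so $\gamma(\mathcal I)\subseteq\alpha(\mathcal I)\widehat\otimes\mathcal B$. Choose $c$ with $\mathfrak n^cV=0$. By Lemma 3.3(b), $\mathcal I$ raises the filtration $(\mathfrak n^kV)[[\hbar]]$ of $V_\hbar$. Being a coideal, it also raises the induced filtration of $V_\hbar^{\otimes n}$. So $F_n'$ vanishes on $\mathcal I^{cn}$, and $\bar F_n$ vanishes on $\mathfrak n^{cn}U(\mathfrak g)$.

Next, $F_n$ and $F_n'$ are lattices in the same $\mathcal U$-module under right translation. By the Brauer–Nesbitt lemma, their reductions have the same composition factors. Every simple $L$-constituent of $\bar F_n$ therefore occurs in $V^{\otimes n}$. Together these facts give
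$$\bar F_n\subseteq\big(U(\mathfrak n)/\mathfrak n^{cn}U(\mathfrak n)\big)^*\otimes\mathbb C[L]_n ,$$
where $\mathbb C[L]_n$ is spanned by the coefficients of $V^{\otimes n}|_L$. The two factors have dimensions $O(n^{\dim N})$ and $O(n^{\dim L})$. Thus $F_{\mathbb K}$ has Gelfand–Kirillov dimension $d$.

**Fifth step: regularity.** By (4.2), the Rees algebra $\mathcal A=\bigoplus F_nx^n$ is admissible, and $F=\mathcal A/(x-1)$. In particular $F_{\mathbb K}$ is Noetherian by Lemma 3.4(b).

The counit makes $\mathbb C[[\hbar]][x]$ a graded $\mathcal A$-module. Resolve its reduction $\mathbb C[x]$ by finitely generated graded free modules over $\bar{\mathcal A}=\mathcal A/\hbar\mathcal A$. By Nakayama's lemma in each degree, this lifts to a resolution $P_\bullet$ over $\mathcal A$.

Let $B$ be a finitely generated $F_{\mathbb K}$-module. Let $B_0$ be the $\mathbb C[[\hbar]]$-span of a finite generating set, and put $\tilde B=\bigoplus F_nB_0\,x^n$. In each degree, $\operatorname{Hom}_{\mathcal A}(P_\bullet,\tilde B)$ is a complex of finite free $\mathbb C[[\hbar]]$-modules. The rank of its $i$-th cohomology is therefore at most the dimension, in the same degree, of $\operatorname{Ext}^i_{\bar{\mathcal A}}(\mathbb C[x],\tilde B/\hbar\tilde B)$.

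This Ext group is a finitely generated graded $\mathbb C[x]$-module, so $x$ acts bijectively on it in high degrees. Taking the direct limit along $x$ is the exact functor of reduction modulo $x-1$. It yields
$$\dim_{\mathbb K}\operatorname{Ext}^i_{F_{\mathbb K}}(\mathbb K,B)\le
\dim_{\mathbb C}\operatorname{Ext}^i_{\mathbb C[G]}\big(\mathbb C,\tilde B/(\hbar,x-1)\tilde B\big).$$

As $G$ is smooth, the right side vanishes for $i>d$. So $\mathbb K$ has projective dimension $e\le d$, and $\operatorname{Ext}^e(\mathbb K,F_{\mathbb K})\ne0$. For $B=F_{\mathbb K}$, generated by $1$, the right side is $0$ if $i\neq d$ and $1$ if $i=d$. Hence $e=d$, and the Ext groups are as claimed.

The same argument applies to right modules. Finally, the global dimension of a Hopf algebra equals the projective dimension of its trivial module [18].

**Last step: descent.** For each $m$, the algebra $F\otimes\mathbb C[[\hbar^{1/m}]]$ is torsion-free and $\hbar$-adically separated, and its reduction modulo $\hbar^{1/m}$ is the domain $\mathbb C[G]$. So it is a domain. Thus $F$ remains a domain over the algebraic closure of $\mathbb K$.

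Apply Subsection 3.3 to $\mathcal A$, $F$, the Hopf structure and $R$. Descending to $C$ gives a matrix quantization $F_C$ of $G$, which proves (d).

Both $F_{\mathbb K}$ and a very general fibre of $F_C$ are scalar extensions of the same algebra over the fraction field of $\Lambda$. All three algebras are Noetherian by Lemma 3.4(b). Growth, the homological invariants of the fifth step, and the property of being a domain over an algebraic closure are unchanged by field extension. This proves the remaining assertions. $\square$

### 4.2. Remark

Conditions (a) and (b) are easy to check. For characters $\lambda,\mu$, the function $\{\lambda,\mu\}/\lambda\mu$ is a homomorphism $G\to(\mathbb C,+)$. So the theorem covers every Poisson group structure on a group with no nonzero additive character. By Proposition 2.2, it also covers every Poisson group structure on a group with $\dim Z\le1$.

## 5. Applications and sharpness

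### 5.1. Global quantized enveloping algebras

Let $F$ be a global quantization of $G$. Gavarini's global quantum duality principle [14] states that
$$F^\vee=\sum_{n\ge0}\hbar^{-n}(\ker\epsilon)^n$$
is a Hopf algebra whose specialization is the co-Poisson Hopf algebra $U(\mathfrak g^*)$. For a matrix quantization, $F^\vee$ is generated by the elements $\hbar^{-1}(T_{ij}-\delta_{ij})$. It agrees with $F$ away from $\hbar=0$. Proposition 2.2(b) and Theorem 4.1 therefore give a general analogue of Jimbo's algebras.

**Corollary 5.1.** *Let $\mathfrak g$ be the Lie bialgebra of any affine Poisson algebraic group. Then $U(\mathfrak g^*)$ is the specialization of a finitely generated flat Hopf algebra over a curve, whose very general fibres are as in Theorem 4.1.*

### 5.2. Poisson subgroups and their quotients

We now obtain global versions of the quantum subgroups and quantum Poisson quotients of [3, §3.4]. In the local setting, the case of Poisson subgroups is due to [8].

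**Theorem 5.2.** *Let $G$ satisfy the conditions of Theorem 4.1. Let $K$ be a closed connected Poisson subgroup with $K\backslash G$ affine. Then $F_C$ can be chosen to contain a Hopf ideal $\mathcal I_K$ and a one-sided coideal subalgebra $\mathcal C_K$ such that*
$$\mathcal I_K\cap\hbar F_C=\hbar\,\mathcal I_K,\qquad\mathcal C_K\cap\hbar F_C=\hbar\,\mathcal C_K,$$
*whose specializations are the ideal of $K$ and the algebra $\mathbb C[K\backslash G]$.*

*Proof.* We first work over $\mathbb C[[\hbar]]$. Since $\mathfrak k\oplus\mathfrak g^*$ is a subalgebra of $\mathfrak d$, the space $X=U(\mathfrak g)/U(\mathfrak g)\mathfrak k$ is a $\mathfrak d$-module quotient of $\mathsf U$. So $X_\hbar$ is a quotient of the regular module $\mathcal U$. By Theorem 3.2(a), the image of $1$ in it is $U_\hbar(\mathfrak k)$-invariant.

A $\mathfrak k$-invariant functional on an $\mathfrak e$-module $M$ is the same as a $\mathfrak g$-invariant functional on $M\otimes X$. Lift the latter by (∗), use (4.1), and evaluate at $1\in X_\hbar$. This lifts the original functional to a $U_\hbar(\mathfrak k)$-invariant one on $M_\hbar$.

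We also need that every finite dimensional $G$-module is a quotient of a sum of tensor powers of $V$. It is certainly a quotient of a submodule $M'$ of such a sum $M$. If $m=\dim M'$, then $M'\cong\wedge^{m-1}M'^*\otimes\wedge^mM'$. The first factor is a quotient of $(M^*)^{\otimes(m-1)}$, and $M^*\cong M$. The second is a character of $L$, hence a summand of a tensor power of $W$.

Take $f\in\mathbb C[K\backslash G]$. Evaluation at the identity is a $K$-invariant functional on the span of its right translates. By the last paragraph, $f(g)=\phi(gv)$ with $\phi$ a $K$-invariant functional on a sum of tensor powers of $V$. Lifting $\phi$, we obtain a lift $\tilde f\in F$ with
$$\tilde f(yu)=\epsilon(y)\tilde f(u)\qquad(y\in U_\hbar(\mathfrak k),\ u\in\mathcal U).$$

Let $F'$ be the image of the restriction map $\operatorname{res}:F\to U_\hbar(\mathfrak k)^*$. It is a flat Hopf algebra with admissible Rees algebra. Put
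$$\mathcal I_K=\ker(\operatorname{res}),\qquad
\mathcal C_K=\{f\in F:(\operatorname{res}\otimes1)\Delta f=1\otimes f\}.$$
Both are kernels of maps to flat modules, which gives the two intersection properties.

Their reductions lie in the ideal of $K$ and in $\mathbb C[K\backslash G]$ respectively. Conversely, $\tilde f\in\mathcal C_K$ and $\tilde f-\epsilon(\tilde f)\in\mathcal I_K$. Since $K\backslash G$ is affine, finitely many $f$ generate its coordinate ring, and the corresponding $f-\epsilon(f)$ generate the ideal of $K$. So the reductions are as claimed.

Finally, descend $F\to F'$ and these finitely many lifts to $C$. The same definitions and the same argument then apply over $C$. $\square$

### 5.3. The variety of Lagrangian subalgebras

Let $\mathfrak g$ now be any Lie bialgebra of dimension $d$. Let $\mathcal L\subseteq\mathbb P(\wedge^d\mathfrak d)$ be the reduced variety of Lagrangian subalgebras of $\mathfrak d$, and let $S=\bigoplus S_n$ be its homogeneous coordinate ring. The Evens–Lu Poisson structure [11] is induced by $\frac12(r-r_{21})$ through the action of $\mathfrak d$, up to the sign convention for $r$.

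**Theorem 5.3.** *There is a finitely generated flat graded algebra $S_C$ over a curve, with $S_C/\hbar S_C=S$, which quantizes the Evens–Lu structure. Its very general fibres are Noetherian and have the Hilbert series of $S$. If $\mathfrak g$ is the Lie bialgebra of a group $G$ as in Theorem 4.1, then $S_C$ can be chosen to be an $F_C$-comodule algebra lifting the action of $G$.*

*Proof.* Let $v\in\wedge^d\mathfrak d$ represent a Lagrangian subalgebra $\mathfrak h$. Then $\mathfrak h$ acts on $v$ by a character $\chi$. Take a basis $e_i$ of $\mathfrak h$ and the dual basis $f^i$ of an isotropic complement, so that $t=\sum(e_i\otimes f^i+f^i\otimes e_i)$.

Put $\xi=\sum\chi(e_i)f^i$. For $a,b\in\mathfrak h$ we have $\langle[\xi,a],b\rangle=\chi([a,b])=0$. So $\xi$ normalizes $\mathfrak h$, and
$$t(v\otimes v)=v\otimes\xi v+\xi v\otimes v\in\mathbb C\,(v\otimes v).$$

Consequently, evaluation at $(v,v,v)$ on $S_a\otimes S_b\otimes S_c$ is a common eigenvector of $t_{12}$ and $t_{23}$. Since $\Phi=1$ on commuting arguments, this functional is fixed by the associativity constraint. As $S$ is reduced, its multiplication $m$ is therefore associative in the Drinfeld category.

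By Theorem 3.2(b), $m\circ J$ makes $S_\hbar=\bigoplus S_n[[\hbar]]$ an associative $U_\hbar(\mathfrak g)$-module algebra. It is admissible by Nakayama's lemma. Theorem 3.2(c) gives
$$J-J_{21}\equiv\tfrac\hbar2(r-r_{21})\pmod{\hbar^2},$$
so the semiclassical bracket is the required one.

Now suppose that $G$ is given. Each $S_n$ is a $\mathfrak d$-module quotient of $\mathfrak d^{\otimes dn}$, and $\mathfrak d$ is a summand of $V$. The coefficients of $S_n[[\hbar]]$ therefore lie in $F$, so $S_\hbar$ is an $F$-comodule algebra. In either case, descend to a curve and apply Lemma 3.4. $\square$

The same proof applies to every closed $\mathfrak d$-stable subvariety of $\mathcal L$.

### 5.4. A group with no finitely generated quantization

Let $G=(\mathbb C^\times)^3\times\mathbb C$, with coordinates $t_1,t_2,t_3,s$. Define a multiplicative Poisson structure by
$$\{t_1,t_2\}=s\,t_1t_2,\qquad\{t_1,t_3\}=\sqrt2\,s\,t_1t_3,\qquad\{t_2,t_3\}=\{s,t_i\}=0 .$$

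**Theorem 5.4.** *No global quantization of this group is finitely generated as an algebra.*

*Proof.* Suppose that $F$ is one. Extend scalars to $\mathbb C[[\hbar]]$. The module $F/\bigcap_n\hbar^nF$ is countably generated, torsion-free and separated over a complete discrete valuation ring, hence free. Its tensor square is then separated, so it inherits the Hopf structure. We may thus assume that $F$ is free.

Now $F$ is a union of subcoalgebras $B$ which are direct summands of finite rank. The reduction of such a $B$ has the form $\bigoplus_\lambda t^\lambda\,\mathbb C[s]_{<n_\lambda}$. Its dual algebra $\prod_\lambda\mathbb C[u]/(u^{n_\lambda})$ is generated by one element. By Nakayama's lemma $B^*$ is generated by one element too, so $F$ is cocommutative.

Let $\bar{\mathbb K}$ be the algebraic closure of $\mathbb K$, with valuation ring $\mathcal V$. Let $\Gamma$ be the group of grouplike elements of $F_{\bar{\mathbb K}}$. By the Cartier–Kostant theorem, $F_{\bar{\mathbb K}}$ is the smash product of an enveloping algebra with $\Gamma$. So it maps onto $\bar{\mathbb K}\Gamma$, and $\Gamma$ is finitely generated.

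Grouplike elements are characters of the algebras $B^*$, and each $B^*$ is presented by one monic polynomial. Thus $\Gamma\subseteq F_{\mathcal V}$, and reduction maps $\Gamma$ onto the character group $\mathbb Z^3$ of $G$.

Since $F_{\mathcal V}/\hbar F_{\mathcal V}$ is commutative, $[\Gamma,\Gamma]$ lies in $\Gamma_1=\Gamma\cap(1+\hbar F_{\mathcal V})$. Sending $1+\hbar f$ to the reduction of $f$ defines a conjugation-invariant homomorphism
$$\theta:\Gamma_1\to(\mathbb C[G],+).$$
On commutators of lifts of the $t_i$, it takes the values $s$ and $\sqrt2\,s$. These are independent over $\mathbb Q$. Hence $\Gamma'=\Gamma/\ker\theta$ is a finitely generated nilpotent group of Hirsch length at least $3+2=5$.

Let $I$ be the augmentation ideal of $\bar{\mathbb K}\Gamma'$. By Quillen [19], the associated graded algebra is the enveloping algebra of a graded Lie algebra whose dimension is that Hirsch length. So $\dim\bar{\mathbb K}\Gamma'/I^n$ grows at least like $n^5$.

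On the other hand, $F/(\ker\epsilon)^n$ is a finite $\mathbb C[[\hbar]]$-module, because $F$ is finitely generated. Its rank is at most the dimension $\binom{n+3}{4}$ of its reduction. After extension of scalars it maps onto $\bar{\mathbb K}\Gamma'/I^n$, a contradiction. $\square$

### 5.5. Remark

If $t_3$ is omitted, the resulting group still has no matrix quantization, by Theorem 4.1. It does have a finitely generated one. The generators are $t_1^{\pm1}$, $t_2^{\pm1}$, $s$ and $(1+\hbar s)^{-1}$, where the $t_i$ are grouplike, $s$ is central, and
$$t_1t_2=(1+\hbar s)\,t_2t_1,\qquad\Delta s=s\otimes1+1\otimes s+\hbar\,s\otimes s .$$
Its fibres at $\hbar\neq0$ are the group algebra of the integral Heisenberg group, which has Gelfand–Kirillov dimension four rather than three. Outside the range of Theorem 4.1, finite generation thus depends on arithmetic properties of the bracket. We have not determined the exact condition.
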